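# The Mariño–Moore–Peradze vanishing theorem for abundant four-manifolds, without gluing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feehan, Kronheimer, Leness and Mrowka proved that the Seiberg–Witten series of an abundant four-manifold of simple type vanishes to order $c(X)-2$. They assumed a conjecture about the links of reducible $PU(2)$ monopoles in the lower Uhlenbeck strata. We give a short direct proof that needs neither the links nor the conjecture. We perturb the equations so that the reducibles in question do not exist. The theorem then follows from Stokes' theorem on one moduli space.

## 1. Introduction

Let $X$ be a closed, connected, oriented smooth four-manifold with $b_1=0$, $b^+>1$ and a homology orientation. Put
$$\chi_h=\tfrac14(\chi+\sigma),\qquad c=\chi_h-(2\chi+3\sigma)=-\tfrac14(7\chi+11\sigma).$$
Write $K_{\mathfrak s}=c_1(\mathfrak s)$ for a spin$^c$ structure $\mathfrak s$, and call $\mathfrak s$ *basic* if $SW(\mathfrak s)\ne0$. The manifold has *simple type* if $K_{\mathfrak s}^2=2\chi+3\sigma$ for all basic $\mathfrak s$. It is *abundant* if $H^2(X;\mathbb Z)$ contains a hyperbolic sublattice orthogonal to all the basic $K_{\mathfrak s}$. Define
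$$\mathbf{SW}^w(h)=\sum_{\mathfrak s}(-1)^{\frac12(w^2+K_{\mathfrak s}\cdot w)}SW(\mathfrak s)\,e^{\langle K_{\mathfrak s},h\rangle},\qquad h\in H_2(X;\mathbb R).$$

**Theorem.** *Suppose that $X$ is abundant and of simple type, and that $c\ge3$. Then $\mathbf{SW}^w$ vanishes to order at least $c-2$ at $h=0$, for every integral lift $w$ of $w_2(X)$.*

### Previous results

Mariño, Moore and Peradze [MMP] conjectured this conclusion for all manifolds of simple type.

The theorem is [FKLM, Theorem 1.1], except that [FKLM] also assumes the *multiplicity conjecture* [FKLM, Conjecture 3.1]. That conjecture concerns the $PU(2)$-monopole cobordism of Pidstrigach and Tyurin [PT]. It says that the link of a Seiberg–Witten stratum, at any Uhlenbeck level, contributes a multiple of $SW(\mathfrak s)$. The proof in [FKLM] compares two cobordism formulas for one Donaldson invariant.

The simplest earlier proof I know is that of Feehan and Leness [FL3, Theorem 1.4(c) and Corollary 1.5]. They cut the cobordism down so far that the instantons do not contribute. Their proof also assumes the conjecture. Both proofs rest on the compactness, transversality and link calculations of [FL1, FL2, FL3], and on gluing theory to define the lower links.

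Later, Feehan and Leness [FL5] removed abundance, using the cobordism formula of [FL4] and a hypothesis on gluing maps. For projective surfaces there is an algebraic route through Mochizuki's formula [GNY], which has a simpler proof in [KMT].

### What is new

The proof below is unconditional, so it gives [FKLM, Theorem 1.1] at full strength. It quotes no theorem about $PU(2)$ monopoles. It uses no gluing, no Donaldson invariants, no link of the instanton stratum or of a lower stratum, and no Segre classes. It does not prove the multiplicity conjecture, but makes it unnecessary here.

Two observations make this possible.

1. A linear least-squares problem compares any configuration with a reference configuration, even one on a different bundle. Points have zero capacity, so the solution is continuous under bubbling. This lets us extend perturbations to all Uhlenbeck levels at once (§4).
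2. Add one complex unknown $z$ and the equation $z^m=0$. This multiplies all counts by $m$ and, for suitable $m$, kills torsion obstructions. A Seiberg–Witten moduli space with zero invariant can then be perturbed to be empty (§5).

The remaining reducibles are finitely many points in the top level, and §6 counts them.

I borrow the cobordism from [PT], the device of cutting away the instantons from [FL3], the blow-up trick from [MM], and finite-dimensional approximation from [BF]. The use of holonomy and of countable sums of perturbations goes back to Donaldson and Floer.

## 2. Standard facts

We use elliptic estimates, gauge slices, the Sard–Smale theorem and the finiteness of the positive stable homotopy groups of spheres. We also use the following four facts. Connections and spinors on $X$ are of class $W^{1,8}\subset C^0$, and gauge transformations are of class $W^{2,8}$.

**(A) Blow-up** [FS]. If $X$ has simple type, the basic structures on $X\#\overline{\mathbb{CP}}{}^2$ are the extensions of the basic $\mathfrak s$ with classes $K_{\mathfrak s}\pm e$, where $e$ is the exceptional class. Each has invariant $SW(\mathfrak s)$.

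**(B) Generic metrics** [DK, §4.3], [KM, Corollary 2.5]. For a generic metric on $X$, every non-flat anti-self-dual $SO(3)$ connection is regular and has finite stabilizer.

**(C) Uhlenbeck compactness** [U1, U2], [DK, §4.4]. Let $A_j$ be connections on a $U(2)$ bundle $E$, with fixed determinant connection and with $F^+_{A_j}$ bounded in $L^8$. Then there are a finite set $S$ and a connection $A$ on a bundle $E'\to X$ with the same determinant, such that:

- $c_2(E')\le c_2(E)-|S|$;
- after determinant-preserving identifications over $X\setminus S$, a subsequence of the $A_j$ converges to $A$ weakly in $W^{1,8}_{\rm loc}(X\setminus S)$.

This is the form used for holonomy perturbations; compare [Kr]. The bound on $F^+$ takes the place of anti-self-duality in the usual proof. It bounds the energy, it gives $W^{1,8}$ estimates in Coulomb gauges, and it forces the energy concentrating at a point to be a positive integer multiple of $8\pi^2$.

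**(D) Orientations** [D, §3], [KM, §2(ii)]. Gauge transformations of determinant one preserve the orientations of the determinant line of $d_A^*+d_A^+$ on $\mathfrak{su}(E)$. A splitting $E=L_1\oplus L_2$ selects an orientation: write $\mathfrak{su}(E)=\mathbb R\oplus\operatorname{Hom}(L_1,L_2)$, and use the homology orientation on the first summand and the complex structure on the second. The orientations selected by two splittings differ by $(-1)^{(c_1(L_1)-c_1(L_1'))^2}$.

## 3. The equations

### The bundles

Suppose the theorem fails, so that $\mathbf{SW}^w$ vanishes to exact order $N\le c-3$. In particular a basic structure exists, and $b^+$ is odd.

By (A), blowing up and replacing $w$ by $w+e$ multiplies the series by $\pm2\sinh\langle e,h\rangle$. This raises both $N$ and $c$ by one and preserves the hypotheses. So we may assume that $X$ contains a sphere of square $-1$ on which the hyperbolic lattice vanishes.

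Put $n=c-1-N\ge2$. A hyperbolic lattice represents every even integer, so we can choose $\Lambda$ in it with $\Lambda^2=2n-4\chi_h$. We shall prove that, for all $h\in H_2(X;\mathbb Z)$,
$$\sum_{\mathfrak s}(-1)^{\frac12(w^2+K_{\mathfrak s}\cdot w)}SW(\mathfrak s)\,\langle K_{\mathfrak s}-\Lambda,h\rangle^N=0.\tag{1}$$
This says that $e^{-\langle\Lambda,h\rangle}\mathbf{SW}^w(h)$ has no term of degree $N$. That function has the same leading term as $\mathbf{SW}^w$, so (1) is the desired contradiction.

Fix a basic structure, with spinor bundles $W^\pm$ and class $K_0$. For each *level* $\ell\ge0$, let $E_\ell$ be the $U(2)$ bundle with $c_1=\Lambda-K_0$ and $c_2=-\ell$. Then
$$p_1:=p_1(\mathfrak{su}(E_\ell))=2\chi+3\sigma+\Lambda^2+4\ell.$$
The instanton operator on $\mathfrak{su}(E_\ell)$ and the Dirac operator on $W^+\otimes E_\ell$ have indices
$$\begin{aligned}\operatorname{ind}_{\mathbb R}(d_A^*+d_A^+)&=-2p_1-6\chi_h=2N+2-2n-8\ell,\\ \operatorname{ind}_{\mathbb C}D_A&=\tfrac14(p_1+\Lambda^2-\sigma)=n+\ell.\end{aligned}\tag{2}$$

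Since $c_1(E_\ell)$ is odd on the sphere, $\mathfrak{su}(E_\ell)$ has no flat connection. Fix a metric of volume one as in (B). Then no split connection on $E_\ell$ is projectively anti-self-dual. The instanton moduli space $I_\ell$ of $E_\ell$ is a manifold, and since $n\ge2$,
$$\dim I_\ell\le 2N-2-8\ell.\tag{3}$$

### Configurations

Fix smooth connections on $\det W^+$ and on the common determinant of the $E_\ell$. A *configuration* of level $\ell$ is a triple $x=(A,\Phi,z)$. Here $A$ is a unitary connection on $E_\ell$ with the given determinant, $\Phi$ is a section of $W^+\otimes E_\ell$, and $z\in\mathbb C$.

Let $\mathcal G$ be the group of unitary automorphisms of $E_\ell$ with constant determinant. It acts trivially on $z$. Let $\mathcal G_1$ be the subgroup with determinant one, so that $\mathcal G/\mathcal G_1=S^1$.

For an integer $m\ge1$, to be chosen in §5, define
$$\mathcal F(x)=\big(\rho(F_A^+)_0-(\Phi\Phi^*)_{00},\ D_A\Phi,\ z^m\big).$$
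Here $\rho$ is Clifford multiplication. The subscript $0$ means trace-free on $E_\ell$, and $00$ means trace-free on both $W^+$ and $E_\ell$. We give the target the $L^8$ norm, regarding the last entry as a constant function.

There are three kinds of configuration.

- Those with $\Phi=0$.
- *Abelian* ones. Here $\Phi\ne0$, and there is an $A$-parallel splitting $E_\ell=L_1\oplus L_2$ with $\Phi\in\Gamma(W^+\otimes L_1)$. The stabilizer in $\mathcal G$ is the circle $\operatorname{diag}(1,t)$.
- *Free* ones, which are all the others. The stabilizer is trivial.

The *type* of an abelian configuration is the spin$^c$ structure $\mathfrak s=W\otimes L_1$. We have $c_1(L_1)-c_1(L_2)=K_{\mathfrak s}-\Lambda$, so $\mathfrak s$ occurs at level $\ell$ exactly when $(K_{\mathfrak s}-\Lambda)^2=p_1$. By simple type and the choice of $\Lambda$, **every basic type occurs at level $0$ and at no other level.** From now on we consider only types that occur at some level $\ell\ge0$.

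For each type, fix a splitting and a smooth connection on $L_1$. Let $\mathcal H_{\mathfrak s}$ be the space of split configurations $(a,\Phi,z)$, where $a$ is the connection form on $L_1$, $d^*a=0$, and $\Phi\in\Gamma(W^+\otimes L_1)$ may be zero. Since $b_1=0$, each abelian gauge class of type $\mathfrak s$ meets $\mathcal H_{\mathfrak s}$ in one orbit of the group $U(1)$ rotating $\Phi$.

On $\mathcal H_{\mathfrak s}$, the first two entries of $\mathcal F$ are the Seiberg–Witten map of $\mathfrak s$, perturbed by a fixed two-form. By our choice of metric, they have no common zero with $\Phi=0$.

### Compactness

Say that $x_j\to x$ *off a finite set $S$* if:

- $z_j\to z$, and $\Phi_j$ is bounded in $L^4$;
- after determinant-preserving identifications over $X\setminus S$, we have $(A_j,\Phi_j)\to(A,\Phi)$ weakly in $W^{1,8}_{\rm loc}(X\setminus S)$.

The convergence is then locally uniform on $X\setminus S$, and $\Phi_j\to\Phi$ in $L^2(X)$. Also $\mathcal F(x_j)\to\mathcal F(x)$ weakly in $L^8_{\rm loc}(X\setminus S)$.

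**Lemma 1.** *Fix $R\ge0$.*

*(a) A sequence of level $0$ with $\|\mathcal F(x_j)\|_\infty\le R$ has a subsequence converging off some $S$ to a configuration of level $\ell\ge|S|$.*

*(b) The sets $Z_{\mathfrak s}(R)=\{x\in\mathcal H_{\mathfrak s}:\|\mathcal F(x)\|_\infty\le R\}$ are bounded in $W^{1,8}$ and compact in $C^0$. Only finitely many are non-empty.*

*Proof.* The Weitzenböck formula says that $D_A^*D_A$ equals $\nabla_A^*\nabla_A+\rho(F_A^+)_0$ plus a fixed endomorphism. Pointwise, we have
$$\langle(\Phi\Phi^*)_{00}\Phi,\Phi\rangle=|(\Phi\Phi^*)_{00}|^2\ge\tfrac14|\Phi|^4.$$
Apply the formula to $\Phi$, pair with $|\Phi|^{12}\Phi$, and integrate by parts on both sides. If $\|\mathcal F(x)\|_\infty\le R$, this gives
$$\int|\Phi|^{12}|\nabla_A\Phi|^2+\tfrac14\int|\Phi|^{16}\le C_R\int\big(|\Phi|^{12}|\nabla_A\Phi|+|\Phi|^{14}\big).$$
Young's inequality bounds $\|\Phi\|_{16}$, and hence $\|F_A^+\|_8$, independently of the level. Clearly $z$ is bounded too.

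For (a), apply (C), and then the local elliptic estimate for $D_{A_j}$. The limiting spinor has $\Phi\in L^{16}$ and $D_A\Phi\in L^\infty$ on $X\setminus S$. A cutoff argument shows that this holds distributionally across $S$, so $\Phi\in W^{1,8}(X)$.

For (b), the Chern–Weil formula and $\ell\ge0$ bound $\|F_A\|_2$. This leaves finitely many possibilities for $c_1(L_1)$. For each of them, the elliptic estimates for $d^*+d^+$ and then for the Dirac operator bound $a$ and $\Phi$ in $W^{1,8}$. The sets are also weakly closed, so they are compact in $C^0$. ∎

## 4. Perturbations that are continuous under bubbling

A *perturbation* $\mathfrak p$ is a smooth $\mathcal G$-equivariant map from configurations to the target of $\mathcal F$, defined at every level. Call it *tame* if:

- its derivative at each point is compact;
- $\|\mathfrak p\|:=\sup_x\|\mathfrak p(x)\|_\infty$ is finite;
- its first two entries vanish when $\Phi=0$;
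- $\mathfrak p(x_j)\to\mathfrak p(x)$ in $L^8$ whenever $x_j\to x$ off a finite set.

For tame $\mathfrak p$, Lemma 1 applies to the solutions of $\mathcal F+\mathfrak p=0$, and the limits are again solutions. If $S=\emptyset$, relative Coulomb gauge and the elliptic estimate make the convergence strong in $W^{1,8}$. A solution with $\Phi=0$ has $[A]\in I_\ell$.

We now construct many tame perturbations. Let $y=(B,\Psi,z')$ be a configuration with $\Psi\neq0$. Let $E_y$ be the smallest $B$-parallel subbundle with $\Psi\in\Gamma(W^+\otimes E_y)$. It is $L_1$ if $y$ is abelian, and the whole bundle if $y$ is free.

Given any configuration $x=(A,\Phi,z)$, of any level $\ell$, consider the least-squares functional
$$J_x(g)=\|\nabla_{A,B}\,g\|_2^2+\|g\Psi-\Phi\|_2^2,\qquad g\in W^{1,2}(\operatorname{Hom}(E_y,E_\ell)).$$

**Lemma 2.** *The functional $J_x$ has a unique minimizer $g_y(x)$. It is zero if $\Phi=0$, and it is the inclusion if $x=y$. Moreover:*

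*(a) The map $x\mapsto g_y(x)\in W^{2,8}$ is smooth and equivariant. Each of its derivatives is bounded on bounded sets.*

*(b) If $x_j\to x$ off a finite set, then $g_y(x_j)\to g_y(x)$ in $L^2$, and $\min J_{x_j}\to\min J_x$.*

*Proof.* We first show that
$$\|g\|_2^2\le C\big(\|\nabla_{A,B}\,g\|_2^2+\|g\Psi\|_2^2\big),\tag{4}$$
with $C$ independent of $A$ and $\ell$. If not, there are $A_j$ and $g_j$ with $\|g_j\|_2=1$ for which the bracket tends to zero. The endomorphisms $k_j=g_j^*g_j$ of $E_y$ are then bounded in $L^1$, and $\|\nabla_Bk_j\|_1\to0$. By Rellich's theorem, a subsequence converges in $L^1$ to a parallel $k\ge0$ with $\int\operatorname{tr}k=1$ and $\langle k\Psi,\Psi\rangle=0$. So $\ker k$ is a proper parallel subbundle containing $\Psi$. This contradicts the definition of $E_y$.

By (4) there is a unique minimizer, and its two special values are clear. It solves
$$\nabla_{A,B}^*\nabla_{A,B}\,g+(g\Psi)\Psi^*=\Phi\Psi^*,$$
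where the $W^+$ factors are contracted. The left side is an invertible operator $W^{2,8}\to L^8$ that depends polynomially on $A$. By (4) and the elliptic estimate, its inverse is uniformly bounded when $A$ ranges over a bounded set. This proves (a).

For (b), put $g_j=g_y(x_j)$. Sections supported away from $S$ are dense in $W^{1,2}$, and $J_{x_j}\to J_x$ on each such section. Hence
$$\limsup_j\min J_{x_j}\le\min J_x.$$
By (4), $g_j$ and $\nabla_{A_j,B}\,g_j$ are bounded in $L^2$. The Kato and Sobolev inequalities then bound $g_j$ in $L^4$. So any subsequence has a further subsequence converging to some $g$, weakly in $W^{1,2}_{\rm loc}(X\setminus S)$ and strongly in $L^2(X)$.

Points are removable for $W^{1,2}$, so $g\in W^{1,2}(X)$. Lower semicontinuity gives $J_x(g)\le\liminf_j\min J_{x_j}$ along this subsequence. Therefore $g=g_y(x)$, and the minima converge. ∎

Write $g=g_y(x)$ and $|g|^2=\operatorname{tr}(g^*g)/\operatorname{rk}E_y$, and put
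$$\hat g=\frac{2g}{1+|g|^2}.$$
Then $|\hat g|\le1$, and $\hat g$ is the inclusion when $x=y$. Let $v=(\eta,\xi,\zeta)$ consist of continuous sections $\eta$ of $i\mathfrak{su}(W^+)\otimes i\mathfrak u(E_y)$ and $\xi$ of $W^-\otimes E_y$, and a number $\zeta\in\mathbb C$. Define
$$\mathfrak p_{y,v}(x)=\big((\hat g\eta\hat g^*)_0,\ \hat g\xi,\ \zeta\big).$$
This is tame, by Lemma 2 and the compactness of $W^{2,8}\subset C^0$. We record three properties.

**(P1)** Let $x$ be near $y$, with both free or both abelian. Then $\hat g$ is an isomorphism $E_y\to E_x$. (In the abelian case its image lies in $L_1$ by equivariance.) As $v$ runs through a countable dense set, the values $\mathfrak p_{y,v}(x)$ are therefore dense in the part of the target fixed by the stabilizer of $x$.

**(P2)** If $y$ is abelian, then $\|\mathfrak p_{y,v}\|=\|\mathfrak p_{y,v}(y)\|_\infty$, because $E_y$ has rank one and $|\hat g|\le1$. Every continuous value fixed by the stabilizer of $y$ occurs as $\mathfrak p_{y,v}(y)$.

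**(P3)** If $y$ is abelian, the function
$$d_y(x)=\min J_x+\big(\|g_y(x)\|_2^2-1\big)^2+|z-z'|^2$$
is smooth, gauge invariant, and continuous under convergence off finite sets. It vanishes only if $z=z'$ and $g_y(x)$ is a parallel isometric embedding carrying $\Psi$ to $\Phi$. Thus it vanishes exactly on the orbit of $y$. Multiplication by a bounded smooth function of $d_y$ preserves tameness.

## 5. Removing the non-basic types

We start in finite dimensions, pass to the abelian equations, and then extend to all configurations.

**Lemma 3.** *Let $V=V'\oplus\mathbb C$ be an oriented real vector bundle of rank $k$ over a compact manifold $T$, with $\dim T\le2k-3$. Let $f$ be a nowhere-zero section over $\partial T$ whose relative Euler class in $H^k(T,\partial T;\mathbb Z)$ vanishes. Put $q_m(v,z)=(v,z^m)$. Then, for all sufficiently divisible $m$, the section $q_m\circ f$ extends to a nowhere-zero section over $T$.*

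*Proof.* Since the Euler class vanishes, $f$ extends without zeros over the $k$-skeleton. Suppose that $q_a\circ f$ extends without zeros over the $j$-skeleton, where $k\le j<\dim T$. The obstruction on each $(j+1)$-cell lies in $\pi_j(S^{k-1})$.

Since $k\le j\le2k-4$, this group is stable and finite, say of order $b$. On each punctured fibre $q_b$ has degree $b$, so it acts on the stable group as multiplication by $b$. Hence $q_{ab}\circ f=q_b\circ q_a\circ f$ extends over the $(j+1)$-skeleton.

Induction gives one value of $m$. Composing with further maps $q_b$ gives all its multiples. ∎

**Lemma 4.** *Suppose that $SW(\mathfrak s)=0$ and that $m$ is sufficiently divisible. Then there is a $U(1)$-equivariant map $\theta_{\mathfrak s}$ from $\mathcal H_{\mathfrak s}$ to the target of the abelian equations such that $\mathcal F+\theta_{\mathfrak s}$ has no zeros. This map is continuous from $C^0$ to $C^0$, has bounded image in $C^0$, and vanishes when $\|\Phi\|_\infty$ is small.*

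*Proof.* On $\mathcal H_{\mathfrak s}$ write $\mathcal F=(\lambda+\nu,z^m)$. Here $\lambda$ is the linear Fredholm operator in $(a,\Phi)$ given by $d^+$ and a fixed Dirac operator, and $\nu$ involves no derivatives. The zeros of $\lambda+\nu$ form a compact set on which $\Phi\ne0$. For large $r$ they therefore lie in the interior of
$$\Omega_r=\{(a,\Phi):\|a\|_\infty\le r,\ \ 1/r\le\|\Phi\|_\infty\le r\}.$$

Choose equivariant finite-rank operators $\pi_j$ with smooth image that converge strongly to the identity on $L^8$. Truncated heat operators will do. For large $j$, and $\pi=\pi_j$,
$$\lambda+\nu+t(\pi-1)\nu\ne0\quad\text{on }\Omega_{2r}\setminus\operatorname{int}\Omega_r,\quad\text{for }0\le t\le1.\tag{5}$$
Otherwise there would be a sequence of zeros with $j\to\infty$. It would be bounded in $W^{1,8}$, and a subsequence would converge uniformly to a zero of $\lambda+\nu$ outside $\operatorname{int}\Omega_r$.

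Let $U'$ be a large finite-dimensional invariant space of smooth sections containing $\operatorname{im}\pi$ and a complement to $\operatorname{im}\lambda$. Put $U=\lambda^{-1}(U')$, and let $\Delta\subset\mathbb C$ be the closed unit disc. The manifold
$$T=\big((\Omega_r\cap U)/U(1)\big)\times\Delta$$
is the product of a ball and a complex projective space. The map $f=(\lambda+\pi\nu,z)$ is a section of the bundle $V\to T$ associated with $U'\oplus\mathbb C$. It has no zeros on $\partial T$.

The difference $d=\dim T-\operatorname{rk}V$ is the Seiberg–Witten dimension of $\mathfrak s$, whatever $U'$ is. So the dimension condition of Lemma 3 holds for large $U'$.

The relative Euler class of $f$ is dual to an element of $H_d(T;\mathbb Z)$, and this group is $0$ or $\mathbb Z$. In the second case the element is $\pm SW(\mathfrak s)$. Indeed, by (5) the invariant can be computed from the zeros of $\lambda+\pi\nu$ in $\Omega_r$, and these all lie in $U$. This is the usual finite-dimensional description of the invariant [BF]. In both cases the Euler class vanishes.

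Lemma 3 now gives a nowhere-zero equivariant map $G:(\Omega_r\cap U)\times\Delta\to U'\oplus\mathbb C$ such that
$$\tau=G-(\lambda+\pi\nu,z^m)$$
vanishes on the boundary. Set $\tau=0$ outside the interior of $\Omega_r\times\Delta$. By Tietze's theorem and averaging over $U(1)$, extend $\tau$ to a bounded, equivariant, $C^0$-continuous map $\mathcal H_{\mathfrak s}\to U'\oplus\mathbb C$.

Let $\beta$ be an invariant $C^0$-continuous cutoff, equal to $1$ on $\Omega_r$ and to $0$ outside $\Omega_{2r}$. Define
$$\theta_{\mathfrak s}=\big(\beta(\pi-1)\nu,\,0\big)+\tau.$$
A zero of $\mathcal F+\theta_{\mathfrak s}$ in $\Omega_r\times\Delta$ would have $\lambda(a,\Phi)\in U'$, so it would be a zero of $G$. A zero elsewhere would have $\tau=0$, hence $z=0$ and $(a,\Phi)\notin\Omega_r$. This is excluded by (5) and the choice of $r$. ∎

By Lemma 1(b), $\mathcal F$ has abelian zeros of only finitely many types, and these types do not depend on $m$. Fix one $m$ that works in Lemma 4 for all the non-basic types among them. For the other non-basic types put $\theta_{\mathfrak s}=0$.

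**Proposition 5.** *There is a tame $\mathfrak p$ such that the solutions of $\mathcal F+\mathfrak p=0$ have the following properties.*

*(a) The free solutions of level $\ell$ are regular. Their quotient $M_\ell$ by $\mathcal G$ is a manifold of dimension $2N+1-6\ell$.*

*(b) Every abelian solution has basic type, and hence level $0$.*

*(c) For each basic $\mathfrak s$, the abelian solutions of type $\mathfrak s$ are regular within $\mathcal H_{\mathfrak s}$. They form finitely many gauge classes, with signed count $m\,SW(\mathfrak s)$.*

*Proof.* Let $R$ bound all the $\theta_{\mathfrak s}$ in $C^0$. Let $Z$ be the disjoint union of the sets $Z_{\mathfrak s}(R+1)$ over the non-basic types, and write $\theta$ for the map on $Z$ given by the $\theta_{\mathfrak s}$.

By Lemma 1(b), $Z$ is compact, and convergence in $Z$ implies weak $W^{1,8}$ convergence. So tame perturbations and the functions $d_y$ are continuous on $Z$, while $\|\mathcal F+\theta\|_8$ is positive and lower semicontinuous. Choose $0<\varepsilon<1$ with
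$$\|\mathcal F+\theta\|_8\ge3\varepsilon\quad\text{on }Z.$$

Each $y\in\operatorname{supp}\theta$ is abelian. By (P2) there is a tame $\mathfrak p_y$ with $\mathfrak p_y(y)=\theta(y)$ and $\|\mathfrak p_y\|\le R$. By (P3) and compactness, there is $\delta_y>0$ such that
$$\|\mathfrak p_y-\theta\|_8<\varepsilon\quad\text{on }Z\cap\{d_y<2\delta_y\}.$$
Cover $\operatorname{supp}\theta$ by finitely many sets $\{d_{y_i}<\delta_{y_i}\}$. Let $b_i$ be a smooth function of $d_{y_i}$ with values in $[0,1]$, equal to $1$ where $d_{y_i}\le\delta_{y_i}$ and to $0$ where $d_{y_i}\ge2\delta_{y_i}$. Put
$$\mathfrak p_0=\sum_i b_i\prod_{j<i}(1-b_j)\ \mathfrak p_{y_i}.$$
The coefficients sum to at most $1$ everywhere, and to $1$ on $\operatorname{supp}\theta$. Hence $\mathfrak p_0$ is tame, $\|\mathfrak p_0\|\le R$, and $\|\mathfrak p_0-\theta\|_8\le\varepsilon$ on $Z$.

Every tame $\mathfrak p$ with $\|\mathfrak p-\mathfrak p_0\|<\varepsilon$ now satisfies (b). Indeed, an abelian solution of non-basic type would have $\|\mathcal F\|_\infty\le R+1$. Up to gauge it would lie in $Z$, where $\|\mathcal F+\mathfrak p\|_8\ge\varepsilon$.

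We next arrange regularity. By (P1) and the Lindelöf property, there are countably many perturbations $\mathfrak q_j$ of the form $\mathfrak p_{y,v}$ whose values span a dense subspace of the target at every free configuration, and of the abelian target at every abelian one. Rescale $\mathfrak q_j$ so that $\|\mathfrak q_j\|\le1$, and so that its first $j$ derivatives are bounded by $1$ on a ball of radius $j$ about a fixed configuration in each level $\ell\le j$. Then
$$\mathfrak p=\mathfrak p_0+\sum_jt_j\mathfrak q_j,\qquad t_j\in\mathbb R,\quad\sum_j|t_j|<\varepsilon,$$
is a smooth Banach family of tame perturbations. By the Sard–Smale theorem, a generic member gives the regularity in (a) and (c).

By (2), the index modulo $\mathcal G_1$ is $2N+2-6\ell$. Dividing by the remaining circle gives the dimension in (a).

Finally, for $0\le t\le1$ the zeros of $\mathcal F+t\mathfrak p$ in $\mathcal H_{\mathfrak s}$ form a compact family on which $\Phi\ne0$. For basic $\mathfrak s$ the expected dimension is zero. The signed count at $t=1$ is therefore the degree at $t=0$, which is $SW(\mathfrak s)$ times the degree of $z^m$. ∎

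## 6. The count

Fix $\mathfrak p$ as in Proposition 5, and fix $h\in H_2(X;\mathbb Z)$. Represent $h$ by connected embedded surfaces $\Sigma_1,\dots,\Sigma_N$ in general position.

Over the space of connections on $E_\ell|_{\Sigma_i}$, let $\mathcal L_i$ be the dual determinant line of $\bar\partial_A$ on $\operatorname{End}_0E_\ell$, as in [DK, §5.2]. Give it a gauge-invariant metric. The restricted bundles $E_\ell|_{\Sigma_i}$ are all isomorphic, so one line bundle serves every level. Scalars act trivially on $\mathcal L_i$, so it descends to each $M_\ell$ and $I_\ell$.

At an abelian configuration of type $\mathfrak s$,
$$\operatorname{End}_0E_\ell=\mathbb C\oplus L_1L_2^{-1}\oplus L_2L_1^{-1}.$$
The element $\operatorname{diag}(1,t)$ acts on these summands with weights $0,-1,1$. By Riemann–Roch, it acts on $\mathcal L_i$ with weight
$$\mu_{\mathfrak s}=2\langle K_{\mathfrak s}-\Lambda,h\rangle.\tag{6}$$

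**Lemma 6.** *There are subsets $\Gamma_1,\dots,\Gamma_N$ of $X$, no three with a common point, and smooth sections $s_i$ of $\mathcal L_i$ over all the $M_\ell$ and $I_\ell$, with the following properties.*

*(a) Every subcollection of the $s_i$ vanishes transversely on each $M_\ell$ and $I_\ell$.*

*(b) Let $x_j$ and $x$ represent points of these manifolds, with $x_j\to x$ off $S$. If $S\cap\Gamma_i=\emptyset$ and $s_i(x_j)=0$ for all $j$, then $s_i(x)=0$.*

*Proof.* Choose a base point on $\Sigma_i$ that lies on no other surface, and a countable $C^1$-dense family of loops in $X$ based there. Choosing the loops one at a time in general position, we can make those with index $i$ miss the surfaces and loops with other indices. Let $\Gamma_i$ be the union of $\Sigma_i$ and its loops.

For a configuration $x$, let $H_k(x)$ record the holonomies of $A$ around the first $k$ loops. Let it also record the values of $\Phi$ at their midpoints, with the $E_\ell$ factor transported to the base point. This is a vector in a finite-dimensional representation of $U(2)$.

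An element of $U(2)$ that fixes every $H_k(x)$ extends to a parallel automorphism fixing $\Phi$. If $x$ represents a point of $M_\ell$ or $I_\ell$, it must be a scalar. A decreasing sequence of compact Lie groups stabilizes, so for some $k$ only scalars fix $H_k(x)$.

The stabilizer of the pair $(A|_{\Sigma_i},H_k(x))$ thus acts trivially on $\mathcal L_i$. A bump function in a slice through this pair gives a bounded, smooth, equivariant section of $\mathcal L_i$ that is non-zero at $x$. (On $\Sigma_i$ use $L^4$ connections, and $W^{1,4}$ gauge transformations with constant determinant.) This section is defined at all levels. It depends only on the restriction of $(A,\Phi)$ to a compact subset of $\Gamma_i$, and continuously so in the $C^0$ norm.

Countably many such sections span $\mathcal L_i$ at every point of every $M_\ell$ and $I_\ell$. Let $s_i$ be a linear combination of them. Take the coefficients to decay so fast that the sum converges uniformly, and in $C^\infty_{\rm loc}$ on these manifolds. Uniform convergence gives (b), and generic coefficients give (a). ∎

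### The ends

Consider a sequence in $M_0$ on which all the $s_i$ vanish. By Lemma 1(a), a subsequence converges off some $S$ to a solution $x$ of level $\ell\ge|S|$. The set $S$ meets at most $2\ell$ of the $\Gamma_i$. So if $x$ is not abelian, at least $N-2\ell$ of the sections vanish at $x$. But (3) and Proposition 5(a) give
$$\dim I_\ell<2(N-2\ell)\quad(\ell\ge0),\qquad\dim M_\ell<2(N-2\ell)\quad(\ell\ge1).$$
By Lemma 6(a), $x$ therefore lies in $M_0$ or is abelian. By Proposition 5(b), its level is $0$ in both cases. Hence $S$ is empty and the convergence is strong.

We conclude that **the common zero set of the $s_i$ in $M_0$ becomes compact when we delete open neighbourhoods of the finitely many abelian solutions.**

### The contribution of an abelian solution

Let $x$ be an abelian solution of type $\mathfrak s$, and let $\epsilon(x)$ be its sign in Proposition 5(c). The linearization at $x$, with gauge fixing for $\mathcal G_1$, commutes with the stabilizer $\operatorname{diag}(1,t)$. It therefore splits into two parts.

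- The fixed part is the linearized abelian equation. It is invertible by Proposition 5(c).
- The other part acts on forms with values in $\operatorname{Hom}(L_1,L_2)$ and spinors with values in $L_2$. The stabilizer acts on these with weight one. So this part is complex linear, and by (2) its complex index is $N+1$.

The stabilizer maps isomorphically onto $\mathcal G/\mathcal G_1$. By the equivariant implicit function theorem, the solutions near $x$, modulo $\mathcal G$, form a space $\kappa^{-1}(0)/S^1$. Here
$$\kappa:\mathbb C^{N+1+k}\to\mathbb C^k$$
is a smooth map defined near $0$ and equivariant for scalar multiplication by $S^1$. Its zeros other than $0$ are free solutions, so they are regular.

Intersect $\kappa^{-1}(0)$ with a small sphere of generic radius and divide by $S^1$. The result is a closed $2N$-manifold $P_x\subset\mathbb{CP}^{N+k}$, cut out transversely by a section of $\mathcal O(1)^{\oplus k}$. With the induced orientation it is homologous to $\mathbb{CP}^N$. An equivariant line bundle over a ball is determined by its weight at the centre. So (6) shows that each $\mathcal L_i$ restricts to $\mathcal O(\mu_{\mathfrak s})$, and
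$$\int_{P_x}c_1(\mathcal L_1)\cdots c_1(\mathcal L_N)=\mu_{\mathfrak s}^N.\tag{7}$$

Up to compact operators, the linearization at any configuration is the sum of $d_A^*+d_A^+$ and complex-linear operators. So (D) orients $M_0$. At $x$, this orientation differs from the one selected by the splitting by $(-1)^{c_1(L_1)^2}$, up to a sign independent of $x$. Since $2c_1(L_1)=K_{\mathfrak s}-K_0$ and $w$ is characteristic,
$$c_1(L_1)^2\equiv\tfrac12(K_{\mathfrak s}-K_0)\cdot w\pmod2.$$
The fixed part of the linearization contributes the further sign $\epsilon(x)$. Thus, up to one overall sign, the boundary orientation of $P_x$ is
$$\epsilon(x)(-1)^{\frac12(w^2+K_{\mathfrak s}\cdot w)}$$
times the orientation used in (7).

### Conclusion

Delete from $M_0$ the open neighbourhoods bounded by the $P_x$. What remains is an oriented $(2N+1)$-manifold $M'$ with compact boundary $\bigsqcup_xP_x$.

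The section $(s_1,\dots,s_N)$ of $\mathcal L_1\oplus\dots\oplus\mathcal L_N$ has compact zero set in $M'$. So the Euler class of this bundle is represented by a closed form with compact support. (For $N=0$ this says that $M'$ is compact.) Stokes' theorem, (7) and Proposition 5(c) give
$$\begin{aligned}0&=\sum_x\epsilon(x)(-1)^{\frac12(w^2+K_{\mathfrak s}\cdot w)}\mu_{\mathfrak s}^N\\&=2^Nm\sum_{\mathfrak s}(-1)^{\frac12(w^2+K_{\mathfrak s}\cdot w)}SW(\mathfrak s)\,\langle K_{\mathfrak s}-\Lambda,h\rangle^N.\end{aligned}$$
This is (1), and the theorem is proved. ∎

## References

[BF] S. Bauer and M. Furuta, *A stable cohomotopy refinement of Seiberg–Witten invariants: I*, Invent. Math. 155 (2004); arXiv:math/0204340.

[D] S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

[DK] S. K. Donaldson and P. B. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

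[FKLM] P. M. N. Feehan, P. B. Kronheimer, T. G. Leness and T. S. Mrowka, *PU(2) monopoles and a conjecture of Mariño, Moore, and Peradze*, Math. Res. Lett. 6 (1999); arXiv:math/9812125.

[FL1] P. M. N. Feehan and T. G. Leness, *PU(2) monopoles. I: Regularity, Uhlenbeck compactness, and transversality*, J. Differential Geom. 49 (1998); arXiv:dg-ga/9710032.

[FL2] P. M. N. Feehan and T. G. Leness, *PU(2) monopoles and links of top-level Seiberg–Witten moduli spaces*, J. Reine Angew. Math. 538 (2001); arXiv:math/0007190.

[FL3] P. M. N. Feehan and T. G. Leness, *PU(2) monopoles. II: Top-level Seiberg–Witten moduli spaces and Witten's conjecture in low degrees*, J. Reine Angew. Math. 538 (2001); arXiv:dg-ga/9712005.

[FL4] P. M. N. Feehan and T. G. Leness, *An SO(3)-monopole cobordism formula relating Donaldson and Seiberg–Witten invariants*, Mem. Amer. Math. Soc. 256 (2018); arXiv:math/0203047.

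[FL5] P. M. N. Feehan and T. G. Leness, *The SO(3) monopole cobordism and superconformal simple type*, Adv. Math. 356 (2019), 106817; arXiv:1408.5307.

[FS] R. Fintushel and R. Stern, *Immersed spheres in 4-manifolds and the immersed Thom conjecture*, Turkish J. Math. 19 (1995).

[GNY] L. Göttsche, H. Nakajima and K. Yoshioka, *Donaldson = Seiberg–Witten from Mochizuki's formula and instanton counting*, Publ. Res. Inst. Math. Sci. 47 (2011).

[KMT] M. Kool, J. Manschot and R. P. Thomas, *A (−2)-shifted symplectic structure for the PU(r) monopole equations*, arXiv:2612.15810.

[Kr] P. B. Kronheimer, *Four-manifold invariants from higher-rank bundles*, J. Differential Geom. 70 (2005); arXiv:math/0407518.

[KM] P. B. Kronheimer and T. S. Mrowka, *Embedded surfaces and the structure of Donaldson's polynomial invariants*, J. Differential Geom. 41 (1995).

[MMP] M. Mariño, G. Moore and G. Peradze, *Superconformal invariance and the geography of four-manifolds*, Comm. Math. Phys. 205 (1999); arXiv:hep-th/9812055.

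[MM] J. W. Morgan and T. S. Mrowka, *A note on Donaldson's polynomial invariants*, Internat. Math. Res. Notices (1992).

[PT] V. Pidstrigach and A. Tyurin, *Localisation of the Donaldson's invariants along Seiberg–Witten classes*, arXiv:dg-ga/9507004.

[U1] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).

[U2] K. Uhlenbeck, *The Chern classes of Sobolev connections*, Comm. Math. Phys. 101 (1985).
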